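\documentclass{article}
\usepackage{amsmath,amssymb,bm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{Assumption}{Assumption}
\newtheorem{Notation}{Notation}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bN}{\bm{N}}
\newcommand{\be}{\bm{e}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\begin{document}

\title{On the Continuous Spectrum of Adiabatic Oscillations of Rotating Gaseous Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
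\maketitle

\begin{abstract}
The Euler-Poisson equations are linearized around a uniformly rotating, stably stratified gaseous star with a physical vacuum boundary. The entropy is smooth up to the surface. Compressibility, the full Coriolis force, centrifugal flattening and the perturbation of self-gravitation are all retained. For a star at rest the eigenfunctions are complete. We prove that every sufficiently small angular velocity $\Omega>0$ destroys this property: for each azimuthal order $m\neq0$ the absolutely continuous spectrum contains the whole interval $[-2\Omega,2\Omega]$. No genericity is assumed. On an open dense subset of this interval the singular spectrum reduces to a discrete set of eigenvalues. Hence there are oscillations whose pressure and gravitational potential die out without dissipation. The cause is a singularity of exponent $3/2$ in the ray dynamics. It arises where the turning surface meets the surface of the star, and it forces wave attractors at a dense set of frequencies.

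\medskip
Key Words and Phrases. Rotating star. Gravito-inertial wave. Completeness of normal modes. Absolutely continuous spectrum. Equation of mixed type. Mourre estimate.

2020 Mathematics Subject Classification. 35P05, 35Q85, 35M12, 37E10, 47A10, 76U05.
\end{abstract}

\section{Introduction}

In a frame which turns about the $x^3$-axis with constant angular velocity $\Omega\geq0$, the adiabatic motion of a self-gravitating gas obeys
\begin{subequations}\label{EP}
\begin{align}
&\partial_t\rho+\dv(\rho\bv)=0,\\
&\rho(\partial_t\bv+\bv\cdot\nabla\bv+2\Omega\be_3\times\bv)+\nabla P+\rho\nabla(\Phi-\tfrac12\Omega^2\varpi^2)=0,\\
&\rho(\partial_tS+\bv\cdot\nabla S)=0,\\
&\Phi=-\cK\rho,\qquad \cK g(\bx):=\mathsf G\int\frac{g(\by)}{|\bx-\by|}d\by .
\end{align}
\end{subequations}
The letters $\rho,\bv,P,S,\Phi$ stand for density, velocity, pressure, specific entropy and gravitational potential, $(\varpi,\phi,z)$ are cylindrical co-ordinates, and $\mathsf G>0$ is a constant.

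\begin{Assumption}
The gas is ideal: $P=\rho^\gamma\exp(S/\mathsf C_V)$ with constants $\mathsf C_V>0$ and $1<\gamma<2$. We put $\nu=1/(\gamma-1)>1$.
\end{Assumption}

Fix an equilibrium whose entropy is smooth up to the surface and increases strictly outward (Definition \ref{adm} below). A small displacement $\bxi$ from it satisfies
\begin{equation}\label{xi}
\partial_t^2\bxi+2\Omega\be_3\times\partial_t\bxi+\bm L\bxi=0,\qquad
\bm L\bxi=\frac{\nabla\delta P}{\rho}-\frac{\delta\rho}{\rho^2}\nabla P+\nabla\delta\Phi,
\end{equation}
where $\delta\rho=-\dv(\rho\bxi)$, $\delta P=-\gamma P\dv\bxi-\bxi\cdot\nabla P$ and $\delta\Phi=-\cK\delta\rho$. A solution of finite energy proportional to $e^{-i\omega t}$ is a normal mode. The question of this article is whether every oscillation is a superposition of normal modes.

For $\Omega=0$ the question was taken up by Eisenfeld \cite{Eis} and re-examined by Makino \cite{Mak}. Makino constructed g-modes, whose frequencies accumulate at $0$, under smallness conditions. He also proved completeness for each spherical harmonic degree, for rational $\nu$ and under analyticity assumptions. In \cite{Mak2} he asks again whether continuous spectrum is absent from stellar oscillations. The stability of the spherical stars is treated by Lin, Wang and Zhu \cite{LWZ}.

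For $\Omega>0$, Dyson and Schutz \cite{DS} obtained a weak expansion over the isolated parts of the spectrum, without determining the nature of those parts. It is known that there is essential spectrum, see \cite{Val}. This does not decide the question, because essential spectrum may consist of dense eigenvalues. In the theory of tides and of mode coupling the expansion in normal modes is taken as a working hypothesis, see \cite{Sch}. We shall show that it fails.

\medskip
{\it Take any spherical star of the above class and give it a small angular velocity $\Omega\ge 0$. For every azimuthal order $m\neq0$, the normal modes are complete if and only if $\Omega=0$. If $\Omega>0$, the absolutely continuous spectrum contains $[-2\Omega,2\Omega]$.}
\medskip

So the accumulation point of the g-modes opens into a band of continuous spectrum. The precise statements are Theorems \ref{main} and \ref{slow}. Smallness of $\Omega$ serves only to verify two geometric conditions and the positivity of the energy.

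Section 2 constructs the rotating equilibria and verifies the geometric conditions. Section 3 writes \eqref{xi} as a first order system with a self-adjoint generator and settles the case $\Omega=0$. At a frequency $0<\omega<2\Omega$ the system is of mixed type, and Section 4 describes its characteristics by a circle map. In Section 5 we prove that this map has attractors for a dense set of $\omega$, and convert them into a vector field on the star. In Section 6 this vector field yields a Mourre estimate and the main theorems. The sources of the method are discussed at the end of Section 5.

\begin{Notation}
From now on $\rho,P,S$ denote equilibrium quantities. $L^2(g)$ is the $L^2$ space on the star with weight $g$. A bar over a number or vector denotes complex conjugation.
\end{Notation}

\section{Existence of slowly rotating equilibria for a prescribed entropy law}

\begin{Assumption}
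A function $\mathsf s\in C^\infty(\mathbb R)$ with $\mathsf s'<0$ is given.
\end{Assumption}

We define functions of $u\in\mathbb R$ by
\[
\theta=\exp\frac{\mathsf s(u)}{\gamma\mathsf C_V},\quad
\beta=\sqrt{-\frac{\theta'}{\theta}},\quad
w=\Big(\frac{\gamma-1}{\gamma}\int_0^{\max(u,0)}\frac{1}{\theta}\Big)^{\nu},\quad f=\frac w\theta .
\]
Then $\rho=f(u)$, $S=\mathsf s(u)$, $P=w(u)^\gamma$ satisfy the equation of state and $\nabla P=\rho\nabla u$. The function $f$ is locally $C^{1,\alpha}$ for some $\alpha>0$, and
\begin{equation}\label{fprime}
f'=w'/\theta+f\beta^2 .
\end{equation}

\begin{Definition}\label{adm}
An admissible equilibrium consists of a bounded convex domain $\fD\subset\mathbb R^3$ and $u\in C^3(\overline\fD)$, both invariant under rotations about the $x^3$-axis and under $z\mapsto-z$, such that

1) $u>0$ in $\fD$, while $u=0$ and $\nabla u\neq0$ on $\partial\fD$;

2) $u-\cK f(u)-\frac12\Omega^2\varpi^2$ is constant in $\fD$.

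\noindent For such an equilibrium we put
\[
\Psi=-\int_0^u\beta,\qquad \bN=\nabla\Psi=-\beta\nabla u,\qquad N=|\bN| .
\]
\end{Definition}

Condition 1) is the physical vacuum condition, and $N$ is the Brunt-V\"ais\"al\"a frequency. Inside $\fD$ the function $u$ is smooth. The spherical stars of \cite[Theorem 1]{Mak}, with $S=\Sigma(\rho^{\gamma-1})$, are admissible when $\Sigma'<0$. This is the stratification assumed there for g-modes. Such stars exist for every $\gamma\in\,]6/5,2[$.

On $\partial\fD$ let $\tau=(\bN\cdot\be_3)^2/N^2$. For $\Omega>0$ we consider two conditions.

\medskip
{\bf (R1):} {\it On $\overline\fD$, $\Hess\Psi(e,e)>0$ for every $e\neq0$ with $|\bN\cdot e|\leq2\Omega|e|$.}

\medskip
{\bf (R2):} {\it $N>2\Omega$ at the poles, and $\Omega^2|d(N^{-2})/d\tau|<1$ on $\partial\fD$ for $0<\tau<1$.}
\medskip

By (R1) the surface has positive curvature. Thus $\tau$ is a co-ordinate on a meridian between the equator and a pole, and (R2) makes sense.

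The next lemma is a form of the classical Antonov-Lebovitz inequality, see \cite{Leb}.

\begin{Lemma}\label{AL}
Let $u_0$ be a spherical admissible equilibrium with $\Omega=0$, and put $\mathcal T=\sqrt{f'(u_0)}\,\cK\sqrt{f'(u_0)}$. On functions of spherical harmonic degree $1$ the largest eigenvalue of $\mathcal T$ is $1$, and its eigenspace is spanned by the $\sqrt{f'(u_0)}\partial_ju_0$. On the degrees $l\geq2$ we have $\|\mathcal T\|\leq3/5$.
\end{Lemma}

Proof. On degree $l$ the radial kernel of $\cK$ is $\frac{4\pi\mathsf G}{2l+1}\min(r,r')^l\max(r,r')^{-l-1}$. It is positive, and for $l\geq2$ it is at most $3/5$ of the kernel for $l=1$. Differentiating 2) gives $\partial_ju_0=\cK(f'\partial_ju_0)$. Since $du_0/dr<0$, this is a radial eigenfunction of one sign for $l=1$. The Perron-Frobenius theorem gives both assertions. $\square$

\medskip
Slowly rotating equilibria are well known to exist, see \cite{JM}. We repeat the short argument because we need $C^3$ convergence.

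\begin{Theorem}\label{exist}
Let $u_0$ be a spherical admissible equilibrium of radius $R$. For small $\Omega>0$ there are admissible equilibria $u_\Omega$ with the same $\mathsf s$ and the same central density, which converge to $u_0$ in $C^3$ as $\Omega\to0$. They satisfy (R1) and (R2).
\end{Theorem}

Proof. Extend $u_0$ by 2). Among continuous functions on $|\bx|\leq2R$ with the required symmetries we solve
\[
u=u_0(0)+\tfrac12\Omega^2\varpi^2+\cK f(u)-\cK f(u)(0).
\]
The linearization at $(u_0,0)$ is the identity plus a compact operator. An element of its kernel has components of even degree only. Those of degree $l\geq2$ vanish by Lemma \ref{AL}. The radial one solves a homogeneous Volterra equation and vanishes too. The implicit function theorem gives solutions $u_\Omega\to u_0$. By the Schauder estimates they are bounded in $C^{3,\alpha}$, so they converge in $C^3$. Hence $\{u_\Omega>0\}$ is a small $C^3$ perturbation of the ball, and $u_\Omega$ is admissible.

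If (R1) failed along a sequence $\Omega\to0$, the spherical star would have a unit vector $e$ with $\bN\cdot e=0$ and $\Hess\Psi(e,e)\leq0$. But for such $e$ we have $\Hess\Psi(e,e)=-\beta r^{-1}du_0/dr$, which is positive, also in the limit $r=0$.

On the surface $N$ is bounded below. As a function of the angle $\vartheta$ between the normal and $\be_3$, the quantity $N^{-2}$ is bounded in $C^2$ and is even about $0$ and $\pi/2$. Therefore $|dN^{-2}/d\vartheta|\leq C|\sin2\vartheta|=C|d\tau/d\vartheta|$, and (R2) follows. $\square$

\section{Self-adjoint realization of the generator}

Fix an admissible equilibrium. We use the unknown $U=(\bv,b,\Pi)$, where $\bv$ is the velocity and
\[
b=\frac{\delta S}{\gamma\mathsf C_V\beta},\qquad\Pi=\frac{\delta P}{w},\qquad\text{so that}\quad \delta\rho=JU:=w'\Pi-\rho\beta b .
\]
Put $\rho_1=\theta w'=w^2/(\gamma P)$. The linearization of \eqref{EP} is
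\begin{equation}\label{lin}
\begin{aligned}
&\partial_t\bv+2\Omega\be_3\times\bv-b\bN+\theta\nabla\Pi+\nabla\delta\Phi=0,\\
&\partial_tb+\bN\cdot\bv=0,\qquad \rho_1\partial_t\Pi+\dv(w\bv)=0 .
\end{aligned}
\end{equation}
A solution of \eqref{xi} gives the solution $U=(\partial_t\bxi,-\bN\cdot\bxi,-\rho_1^{-1}\dv(w\bxi))$. Conversely the velocity of a solution of \eqref{lin} solves \eqref{xi}. In particular the normal modes with $\omega\ne0$ correspond to each other. We work in the Hilbert space $\fH$ with the norm
\[
\|U\|^2=\int_\fD\big(\rho|\bv|^2+\rho|b|^2+\rho_1|\Pi|^2\big)d\bx .
\]

Let $\mathfrak W=\{\Pi\in L^2(\rho_1):\nabla\Pi\in L^2(\rho)\}$. We have $\rho\asymp u^\nu$, $\rho_1\asymp u^{\nu-1}$ and $\nu>1$, so Hardy's inequality gives $\int u^{\nu-2}|\Pi|^2\leq C\|\Pi\|_{\mathfrak W}^2$. Consequently $C_0^\infty(\fD)$ is dense in $\mathfrak W$, and
\begin{equation}\label{cpt}
\mathfrak W\hookrightarrow L^2(\rho_1)\quad\text{is compact}.
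\end{equation}
Define $Z_0=Z_a+Z_b$ by
\[
iZ_aU=(\theta\nabla\Pi,\ 0,\ \rho_1^{-1}\dv(w\bv)),\qquad
iZ_bU=(2\Omega\be_3\times\bv-b\bN,\ \bN\cdot\bv,\ 0),
\]
on the domain $\mathsf D(Z_0)$ given by $\Pi\in\mathfrak W$ and $\dv(w\bv)\in L^2(1/\rho_1)$. By the density just noted, $-\rho_1^{-1}\dv(w\,\cdot)$ is the adjoint of the closed operator $\theta\nabla$. Since $Z_b$ is bounded and symmetric, $Z_0$ is self-adjoint.

The operator $J:\fH\to L^2(\fD)$ is bounded, and $J^*g=(0,-\beta g,g/\theta)$. For $g\in H^1(\fD)$ one computes $iZ_0J^*g=(\nabla g,0,0)$. Thus \eqref{lin} reads
\[
\partial_tU+iZU=0,\qquad Z=Z_0(1-K),\qquad K=J^*\cK J .
\]
Here $K$ is compact and $Z-Z_0$ is bounded, so $e^{-itZ}$ is a group. The energy is $\mathcal E(U)=((1-K)U|U)$.

The moments $M_0=\int\delta\rho$, $M_1=\int\bx\,\delta\rho$, $M_2=\int\rho\bv$ of a solution satisfy
\[
\dot M_0=0,\qquad\dot M_1=M_2,\qquad\dot M_2=-2\Omega\be_3\times M_2-\Omega^2\be_3\times(\be_3\times M_1).
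\]
In the last equation the gravitational forces cancel by the symmetry of $\cK$.

\begin{Definition}
$\fH_m$ is the space of $U\in\fH$ whose cylindrical components depend on $\phi$ through the factor $e^{im\phi}$. $\fH_m^0$ is its subspace defined by $M_0=0$, $M_1=M_2=0$. $Z_m$ is the part of $Z$ in the invariant subspace $\fH_m^0$.
\end{Definition}

The constraints fix the mass and the center of mass. They are void if $|m|\geq2$. Consider the condition

\medskip
{\bf (E$_m$):} {\it $\mathcal E(U)>0$ for all $U\in\fH_m^0\setminus\{0\}$.}

\begin{Theorem}\label{sa}
Under (E$_m$), $\sqrt{\mathcal E}$ is an equivalent norm on $\fH_m^0$, for which $Z_m$ is self-adjoint. For the stars of Theorem \ref{exist} with small $\Omega\geq0$, (E$_m$) holds for all $m\neq0$ simultaneously.
\end{Theorem}

Proof. Define $K_C$ like $K$, with the kernel $\mathsf G|\bx-\by|^{-1}-C(1+\bx\cdot\by)$. Then
\[
((1-K_C)U|U)=\mathcal E(U)+C(|M_0|^2+|M_1|^2).
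\]
This is positive on $\fH_m$ for large $C$. Otherwise, as $C\to\infty$, unit vectors violating positivity would have a weak limit $U$ with $M_0=0$, $M_1=0$ and $(KU|U)\geq1\geq\|U\|^2$. Replacing its velocity by $0$, we would contradict (E$_m$).

Fix such a $C$. Since $K_C$ is compact, $1-K_C$ is invertible on $\fH_m$. We put there
\begin{equation}\label{H}
Q=(1-K_C)^{1/2},\qquad H=QZ_0Q .
\end{equation}
Then $H$ is self-adjoint. The operator $Q^{-1}HQ=Z_0(1-K_C)$ differs from $Z$ by a bounded operator which vanishes on $\fH_m^0$. So the two groups agree on $\fH_m^0$. Hence $Q$ identifies $Z_m$ unitarily with the part of $H$ in a reducing subspace of finite codimension.

For the second assertion put $g=\delta\rho/\sqrt{f'(u)}$. By \eqref{fprime} and the Schwarz inequality, $\|g\|_{L^2}\leq\|U\|$. Let $\Omega=0$. Lemma \ref{AL} and $\int x^j\partial_j\rho\neq0$ give $c\in\,]0,1[$ such that
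\[
(\sqrt{f'}\cK\sqrt{f'}g|g)-\Big|\int\bx\sqrt{f'}g\Big|^2\leq(1-c)\|g\|^2_{L^2}
\]
for all $g$ without radial component. The form on the left is norm-continuous in $\Omega$, because $f'(u_\Omega)$ converges uniformly. So for small $\Omega$ we have $\mathcal E(U)\geq\frac c2\|U\|^2$ on every $\fH_m^0$ with $m\ne0$. $\square$

\medskip
With $\mathsf R=(Z_0-i)^{-1}$ we have
\begin{equation}\label{res}
(H-i)^{-1}=Q^{-1}\big(1-i\mathsf R(Q^{-2}-1)\big)^{-1}\mathsf RQ^{-1}.
\end{equation}
Since $Q-1$ is compact, so is $(H-i)^{-1}-\mathsf R$. Thus $H$ and $Z_0$ have the same essential spectrum.

For comparison we treat the star at rest, where the conclusion is the one expected from \cite{Eis,Mak}.

\begin{Proposition}\label{rest}
For a spherical admissible equilibrium with $\Omega=0$ and $m\neq0$, the eigenfunctions of $Z_m$ are complete in $\fH_m^0$.
\end{Proposition}

Proof. The operators are reduced by the spherical harmonic degree $l$. It suffices to show that on each degree the essential spectrum of $Z_0$ is contained in $\{0\}$, for then the spectrum of $H$ on that degree is countable.

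Suppose that $\|U_n\|=1$, $U_n\rightharpoonup0$ and $(Z_0-\omega)U_n\to0$ with $\omega\neq0$. By \eqref{cpt}, $\Pi_n\to0$. Let $V^r_n,V^h_n$ be the radial and the poloidal horizontal amplitudes of $\bv_n$, and put $y_n=r^2wV_n^r$. The amplitude of $\dv(w\bv_n)$ is $r^{-2}y_n'-l(l+1)wV_n^h/r$. Thus $y_n'$ is bounded in $L^2(u^{1-\nu}dr)$ on $[\epsilon,R]$. Since $y_n\in L^2(u^{-\nu}dr)$ there, we get $y_n(R)=0$ and $|y_n|^2\leq C_\epsilon u^\nu$. So $\rho|V_n^r|^2$ is uniformly bounded on $[\epsilon,R[$, and it tends to $0$ pointwise. As $N=O(r)$, it follows that $\bN\cdot\bv_n\to0$ in $L^2(\rho)$.

The equation for $b$ now gives $b_n\to0$. Pairing the equation for $\bv$ with $\bv_n$ and integrating by parts gives $\bv_n\to0$, a contradiction. $\square$

\section{Rays in the meridian plane}

In this section and the next we suppose $\Omega>0$, (R1) and (R2). Let $D$ be the section of $\fD$ by the plane $x^2=0$, with points $q=(x,z)$. There $\bN=(N_1,N_2)$. We extend $\Psi$ to a neighborhood of $\overline D$ as a $C^3$ function with the same symmetries. For $0<\omega<2\Omega$ put $a=\sqrt{4\Omega^2-\omega^2}$ and
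\begin{equation}
h=a^2dx^2+d\Psi^2-\omega^2dz^2 .
\end{equation}
This quadratic form appears when $b$ and the azimuthal velocity are eliminated from \eqref{lin}; see \eqref{Boff}. Its determinant is $-a^2\Delta$, where
\[
\Delta=\omega^2+\frac{\omega^2}{a^2}N_1^2-N_2^2 .
\]
It has null vectors exactly on $\mathcal R=\{q\in\overline D:\Delta\geq0\}$, namely the multiples of
\begin{equation}\label{slopes}
e_\pm=(p_\pm,1),\qquad p_\pm=\frac{-N_1N_2\pm a\sqrt\Delta}{a^2+N_1^2}.
\end{equation}
Points with $\Delta=0$ are called turning points. Those on $\partial D$ are called corners. We put
\[
\Gamma=\{q\in\mathcal R:\ \Delta=0\text{ or }q\in\partial D\}.
\]

On $\partial D$ we have $a^2\Delta/N^2=\omega^2a^2N^{-2}+\omega^2-4\Omega^2\tau$. This is positive at $\tau=0$. By (R2) and $\omega^2a^2\leq4\Omega^4$, it is negative at $\tau=1$ and has negative derivative in $\tau$. So there are exactly four corners $(\pm x_c,\pm z_c)$, at which $\Delta|_{\partial D}$ has simple zeros. The set $\mathcal R\cap\partial D$ consists of two arcs, which we call the surface arcs. Since $\partial_\omega\Delta>0$, their end points move toward the poles with non-zero speed as $\omega$ increases.

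\subsection{The two families of rays}

\begin{Lemma}\label{rays}
1) For each sign, $\mathcal R$ is a disjoint union of compact integral curves of $e_\pm$, called $\pm$rays. Two of them are single points of the open surface arcs, the $\pm$glancing points, where $e_\pm=(\pm\omega/a,1)$ is tangent to $\partial D$. Every other ray meets $\Gamma$ exactly in its two ends, with $\bN\cdot e_\pm>0$ at the upper end and $\bN\cdot e_\pm<0$ at the lower end. At turning points $e_\pm\cdot\nabla\Delta\neq0$.

2) There is a continuous function $I_\pm(q,\omega)$ which labels the $\pm$rays bijectively by a compact interval, whose ends correspond to the glancing points. Where $\Delta>0$,
\[
d_qI_\pm=\lambda_\pm(dx-p_\pm dz),\qquad\lambda_\pm>0,
\]
and $I_\pm,\lambda_\pm$ are $C^1$ in $(q,\omega)$. The full differential $dI_\pm$ in $(q,\omega)$ extends continuously to $\Delta=0$, and $\lambda_\pm$ stays positive.

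3) Near a turning point there is a $C^1$ function $T(I,\omega)$, of class $C^2$ in $I$ and with $T_I>0$, such that on $\Delta=0$
\begin{equation}\label{T}
I_-=T(I_+,\omega),\qquad dI_-=T_I\,dI_++T_\omega\,d\omega .
\end{equation}
As $q\in\mathcal R$ tends to the turning point, with $\omega$ fixed,
\begin{equation}\label{threehalves}
I_-=T\big(I_++(k_0+o(1))\Delta^{3/2},\,\omega\big),\qquad k_0\neq0 .
\end{equation}
\end{Lemma}

Proof. Put
\[
e(\chi)=\Big(\frac\omega a\cos\chi,1\Big),\qquad F=\omega\sin\chi-\bN\cdot e(\chi),\qquad\kappa=\Hess\Psi(e(\chi),e(\chi)).
\]
The null vectors \eqref{slopes} correspond to the points of $\cS=\{(q,\chi):F=0\}$. By (R1), $\kappa>0$ near the part of $\cS$ over $\overline D$. Since $e\cdot\nabla F=-\kappa$, the set $\cS$ is a $C^2$ surface there, and the $C^1$ vector field
\[
Y=F_\chi\,e(\chi)\cdot\nabla+\kappa\,\partial_\chi
\]
is tangent to it. On $\cS$ one checks
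\[
F_\chi^2=\Delta,\qquad F_{\chi\chi}=-N_2,\qquad F_\chi\cos\chi=\omega-N_2\sin\chi .
\]
The sheet $\cS_\pm=\{q\in\overline D,\ \pm F_\chi\geq0\}$ is the graph of a continuous function $\chi_\pm$ on $\mathcal R$, and $e(\chi_\pm)=e_\pm$. The mirror $x\mapsto-x$ exchanges the sheets, so for 1) and 2) we consider $\cS_+$. There $|\chi|<\pi$, because $F_\chi=-\omega$ at $\chi=\pi$.

1) Use $\chi$ as the parameter on the orbits of $Y$. Then
\[
\frac{dz}{d\chi}=\frac{F_\chi}\kappa,\qquad\frac{d\Psi}{d\chi}=\frac{\omega F_\chi\sin\chi}{\kappa},\qquad
\frac{dF_\chi}{d\chi}=-\frac{\omega}{\sin\chi}\quad\text{when }F_\chi=0 .
\]
Follow an orbit from a point of $\cS_+$ toward $\chi=0$. By these formulas $F_\chi$ becomes and remains positive, and $\Psi$ decreases strictly. So the orbit reaches $\chi=0$ without meeting $\Gamma$ again. Conversely, an orbit starting at $\chi=0$ meets $\Gamma$ in each direction before $|\chi|=\pi$.

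The points with $\chi=0$ are the critical points of $\Psi$ on the chords of $\overline D$ parallel to $e(0)$. Each is a strict local minimum on its line, so each chord has exactly one. The two chords which are single points give the glancing points, and there $\Delta=\omega^2$. Finally $Y\Delta=Y(F_\chi^2)$ gives $e\cdot\nabla\Delta=2YF_\chi$. At turning points this equals $-2\kappa N_2\neq0$.

2) Let $\hat I_+(q,\chi,\omega)$ be the value of $x-\omega z/a$ at the point where the orbit reaches $\chi=0$. This is a $C^1$ function near $\cS_+$. We put $I_+=\hat I_+(q,\chi_+,\omega)$.

The form $\alpha=dx-\frac\omega a\cos\chi\,dz$ annihilates $Y$. For fixed $\omega$ we have $F_\chi d\chi=\kappa\,dz-F_x\alpha$ on $\cS$. Cartan's formula then gives, on $\cS$, the Lie derivative
\[
\mathcal L_Y\alpha=\frac\omega a\sin\chi\,(\kappa\,dz-F_\chi d\chi)=\frac\omega aF_x\sin\chi\ \alpha .
\]
On $\chi=0$ the forms $d\hat I_+$ and $\alpha$ agree. Hence, on $\cS$,
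\[
d\hat I_+=\lambda\alpha,\qquad\lambda=\exp\Big(-\int_0^\chi\frac{\omega F_x\sin\chi}{a\kappa}d\chi\Big),
\]
the integral being taken along the orbit. The function $\lambda$ is $C^1$ in all variables. So $\hat I_+$ is $C^2$ on $\cS$, although $Y$ is only $C^1$.

Now let $\omega$ vary, and write $d'$ for the differential in $(q,\omega)$. From $Y\hat I_+=0$ and $F_\chi d\chi=-d'F$ we obtain
\[
d\hat I_+=d'\hat I_++\kappa^{-1}(e\cdot\nabla\hat I_+)\,d'F\qquad\text{on }F=0.
\]
The coefficients are continuous across $F_\chi=0$. This proves 2).

3) Define $\hat I_-$ in the same way, by the value of $x+\omega z/a$ at $\chi=\pi$. Near a point with $F_\chi=0$ both $\hat I_\pm$ are first integrals of $Y$, and their differentials on $\cS$ are positive multiples of $\alpha$. So $\hat I_-=T(\hat I_+,\omega)$ on $F=0$, with $T$ as stated. This and the last display give \eqref{T}.

Put $I^\sharp=\hat I_+(q,\chi_-,\omega)$, so that $I_-=T(I^\sharp,\omega)$. Follow the integral curve of $e_-$ from $q$ to the nearby curve $\Delta=0$, leaving $D$ if necessary. Along it $I^\sharp$ is constant, and at its end $I^\sharp=I_+$. Moreover
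\[
\frac{dI_+}{dz}=\lambda_+(p_--p_+)=-\frac{2a\lambda_+}{a^2+N_1^2}\sqrt\Delta,\qquad\frac{d\Delta}{dz}=-2\kappa N_2+o(1).
\]
Integration gives \eqref{threehalves}. $\square$

\subsection{The circle map}

By Lemma \ref{rays}, $I_+$ maps the set of upper ends of $+$rays homeomorphically onto an interval, and likewise the set of lower ends. The two sets share only the glancing points. So $\Gamma$ is a Jordan curve.

\begin{Definition}
$\iota_\pm$ is the orientation reversing involution of $\Gamma$ which exchanges the ends of each $\pm$ray, and $\sB=\iota_+\iota_-$.
\end{Definition}

Let $\Gamma_\pm$ be $\Gamma$ with the $C^2$ structure given by arc length near the $\pm$glancing points and by $I_\pm$ elsewhere. Then $\iota_\pm$ is a $C^2$ diffeomorphism of $\Gamma_\pm$. Indeed it is the identity in the charts $I_\pm$. Near a glancing point, the other end of the ray through $q\in\partial D$ is $\exp(te_\pm)q$, where $t$ solves
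\[
\int_0^1(\bN\cdot e_\pm)\big(\exp(ste_\pm)q\big)ds=0 .
\]
The left side is $C^2$ in $(t,q,\omega)$. At the glancing point $e_\pm\cdot\nabla(\bN\cdot e_\pm)=\kappa$, so its $t$-derivative is $\kappa/2\neq0$.

The identity map $\Gamma_+\to\Gamma_-$ is a $C^2$ diffeomorphism away from the corners. At a corner $e_\pm$ is transversal to $\partial D$, and by \eqref{T} the one-sided derivatives of this map agree, including those in $\omega$. Thus the curves $\Gamma$, $0<\omega<2\Omega$, form a $C^1$ cylinder on which $\iota_\pm$ act as $C^1$ diffeomorphisms. The failure of $C^2$ at the corners has the following consequence.

\begin{Lemma}\label{even}
For no $\omega\in\,]0,2\Omega[$ is $\sB$ of finite even order.
\end{Lemma}

Proof. By a flag we mean a point of $\Gamma$ together with one of its two sides. Consider germs from one flag to another which, in one-sided $C^2$ charts, have the form
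\[
t\mapsto ct\,(1+k\sqrt t+o(\sqrt t)),\qquad t\to+0,\quad c>0 .
\]
For a $C^2$ germ $k=0$. For a composition $k=k_1+\sqrt{c_1}\,k_2$. In particular the sign of $k$ does not depend on the charts.

By \eqref{T} and \eqref{threehalves}, the identity $\Gamma_+\to\Gamma_-$ has $k\neq0$ at exactly four flags, namely the corners with the sides facing the surface arcs. Fix one of them, $\mathsf f$. The four flags are $\sigma\mathsf f$, where $\sigma$ is $\pm\mathrm{id}$ or one of the two mirrors $x\mapsto-x$, $z\mapsto-z$. Since $I_\pm(-q)=-I_\pm(q)$, the signs of $k$ at $\mathsf f$ and $-\mathsf f$ agree. A mirror $\sigma$ reverses the orientation and satisfies $\sigma\iota_+\sigma^{-1}=\iota_-$.

Suppose that $\sB$ has even order $n$. Then $\iota_\pm$ generate a dihedral group of order $2n$, in which they are not conjugate. Together with the four symmetries they generate a finite group. Write $\sB^n$ as $n$ repetitions of
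\[
\Gamma_+\xrightarrow{\ \mathrm{id}\ }\Gamma_-\xrightarrow{\ \iota_-\ }\Gamma_-\xrightarrow{\ \mathrm{id}\ }\Gamma_+\xrightarrow{\ \iota_+\ }\Gamma_+,
\]
and follow $\mathsf f$. At an arrow $\mathrm{id}$ the current flag is $g\mathsf f$, with $g$ a word in $\iota_\pm$. The length of $g$ is even at the arrows $\Gamma_+\to\Gamma_-$ and odd at the arrows $\Gamma_-\to\Gamma_+$.

The arrow contributes to $k$ only if $g\mathsf f=\sigma\mathsf f$ for one of the symmetries. Then $\sigma^{-1}g$ has finite order and fixes a flag, so it is the identity. If $\sigma=g$ were a mirror, $\iota_\pm$ would be conjugate in the dihedral group. Hence $g=\pm\mathrm{id}$, and its length is even.

So all non-zero contributions come from $\Gamma_+\to\Gamma_-$ at $\pm\mathsf f$, and they have the same sign. The first arrow does contribute. Therefore $k\neq0$ for $\sB^n$, which contradicts $\sB^n=\mathrm{id}$. $\square$

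\subsection{Dependence on the frequency}

Orient $\Gamma$ so that $I_+$ increases along the upper ends of the $+$rays. By $T_I>0$, $I_-$ then increases along the upper ends of the $-$rays. Inequalities between vectors tangent to $\Gamma$ refer to this orientation. The push-forwards $\iota_{\pm*}$ reverse them.

Let $X$ be a plane vector field along $\Gamma$, tangent to $\partial D$ on the surface arcs. It induces a field $[X]$ tangent to $\Gamma$ by $[X]I_\pm=dI_\pm(X)$. The two prescriptions agree by \eqref{T}. In the same way $\partial_\omega$ induces a continuous field $\Xi$ on the cylinder, with $\Xi\omega=1$. For $\xi=[X]$ or $\xi=\Xi$ the field $\xi-\iota_{\pm*}\xi$ is tangent to $\Gamma$, and $I_\pm\circ\iota_\pm=I_\pm$ shows that at both ends of a $\pm$ray which is not a point
\begin{equation}\label{ends}
\operatorname{sign}(\xi-\iota_{\pm*}\xi)=\operatorname{sign}\big(\xi I_\pm|_{\rm upper\ end}-\xi I_\pm|_{\rm lower\ end}\big).
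\end{equation}

Where $\Delta>0$, $h$ is a positive multiple of $d_qI_+\,d_qI_-$. Writing $e_\pm$ also for the derivative $e_\pm\cdot\nabla$, we have $e_\pm I_\pm=0$ and $\pm e_\pm I_\mp>0$. Hence, with positive $C^1$ functions $c_\pm$,
\begin{equation}\label{Lie}
\mathcal L_Xh(e_\pm,e_\pm)=\pm c_\pm\,e_\pm(XI_\pm),\qquad
\partial_\omega h(e_\pm,e_\pm)=\pm c_\pm\,e_\pm(\partial_\omega I_\pm)
\end{equation}
for every $C^1$ field $X$ on $\overline D$. Since $\partial_\omega h=-2\omega(dx^2+dz^2)$, \eqref{ends} and \eqref{Lie} give
\begin{equation}\label{mono}
\iota_{+*}\Xi-\Xi\geq0,\qquad\iota_{-*}\Xi-\Xi\leq0 .
\end{equation}
Each inequality is strict except possibly at the fixed points of the involution concerned. The two involutions have no common fixed point. Therefore
\begin{equation}\label{monoB}
\sB_*\Xi-\Xi=\iota_{+*}(\iota_{-*}\Xi-\Xi)+(\iota_{+*}\Xi-\Xi)>0 .
\end{equation}

\section{Existence of attractors and of multipliers}

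\begin{Definition}
A multiplier at the frequency $\omega$ is a $C^1$ vector field $X$ on $\overline D$, tangent to $\partial D$, such that $\mathcal L_Xh(e_\pm,e_\pm)>0$ at all points of $\mathcal R$. The set of $\omega\in\,]0,2\Omega[$ which admit a multiplier is denoted by $\cO_+$.
\end{Definition}

By compactness $\cO_+$ is open. The aim of this section is to show that it is dense.

\subsection{Attractors}

\begin{Proposition}\label{attr}
Every open subinterval of $]0,2\Omega[$ contains a set of positive measure of frequencies for which $\sB$ has periodic points and all of them are hyperbolic.
\end{Proposition}

Proof. Shrink the interval and take $C^1$ co-ordinates $(y,\omega)$, $y\in\mathbb R/\mathbb Z$, on the cylinder. Approximate $\Xi$ uniformly by a smooth field of the form $\partial_\omega+c(y,\omega)\partial_y$, and straighten this field by its flow. By \eqref{monoB} we then have $\partial_\omega\sB(y,\omega)>0$.

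The rotation number of such a family is continuous and non-decreasing, and it increases strictly at irrational values \cite[Section 11.1]{KH}. So if it is constant, it is rational. If it is not constant, it takes at an interior point $\omega_0$ a value $j/n$ in lowest terms with $n$ even. Passing to a lift, put $G(y,\omega)=\sB^n(y,\omega)-y-j$. The function $G(\cdot,\omega_0)$ has a zero, and by Lemma \ref{even} it does not vanish identically. As $G_\omega>0$, it takes both signs for $\omega$ slightly to one side of $\omega_0$.

In either case there is a subinterval with constant rotation number $j/n$. Over it the periodic points form the curve $G=0$, which is locally a $C^1$ graph $\omega=\omega(y)$. The non-hyperbolic periodic points are the critical points of $\omega(y)$. By Sard's theorem their frequencies form a null set. $\square$

\subsection{A vector field on $\Gamma$}

A corner $c$ traces a $C^1$ curve on the cylinder. Its velocity is $\Xi+\varepsilon_c$, where $\varepsilon_c\neq0$ is tangent to $\Gamma$ and points out of the surface arc. Let $g_k^c$, $k\geq0$, be the alternating word of length $k$ in $\iota_\pm$ whose first applied factor is $\iota_-$ if $\varepsilon_c>0$, and $\iota_+$ if $\varepsilon_c<0$.

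We call $\omega$ exceptional if, for some $k$ and some corners $c,c'$, the curves $g_k^c(c)$ and $c'$ meet at $\omega$ with different velocities. For given $k,c,c'$ such meetings are isolated. So only countably many frequencies are exceptional.

\begin{Proposition}\label{field}
Suppose that $\omega$ is not exceptional, and that $\sB$ has periodic points, all hyperbolic. Then there is a continuous tangent field $\xi$ on $\Gamma$ such that
\begin{equation}\label{xiineq}
\iota_{+*}\xi<\xi<\iota_{-*}\xi,
\end{equation}
and $\xi(c)$ is a positive multiple of $\varepsilon_c$ at every corner.
\end{Proposition}

Proof. Write a positive field as $\zeta_a+\zeta_r$, where $\zeta_a$ vanishes near the repelling periodic points and $\zeta_r$ near the attracting ones. The series
\[
\eta=\sum_{k\geq0}\sB^k_*\zeta_a-\sum_{k\geq1}\sB_*^{-k}\zeta_r
\]
converge geometrically, and $\eta-\sB_*\eta=\zeta_a+\zeta_r>0$. Hence $\zeta:=\iota_{-*}\eta-\iota_{+*}\eta>0$. The field $\xi_0=2\eta+\iota_{+*}\eta+\iota_{-*}\eta$ satisfies \eqref{xiineq}, because
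\[
\xi_0-\iota_{+*}\xi_0=\zeta-\iota_{+*}\zeta,\qquad\iota_{-*}\xi_0-\xi_0=\zeta-\iota_{-*}\zeta .
\]

It remains to adjust the signs at the corners. Fix $c$ and write $g_k=g_k^c$. By \eqref{mono} and induction as in \eqref{monoB}, the vector $g_{k*}\Xi-\Xi$ at $g_k(c)$ is a non-negative multiple of $g_{k*}\varepsilon_c$. It is a positive multiple if $k\geq2$. If $g_k(c)$ is a corner $c'$, the velocities agree, that is, $\varepsilon_{c'}=g_{k*}\varepsilon_c+(g_{k*}\Xi-\Xi)$. Therefore
\begin{equation}\label{conn}
g_{k*}\varepsilon_c=t\,\varepsilon_{c'}\quad\text{with }0<t\leq1,\quad\text{and }t<1\text{ if }k\geq2 .
\end{equation}
In particular $c$ is not a repelling periodic point of $g_2=\sB^{\pm1}$. So the derivatives of $g_k$ decay geometrically on a neighborhood of $c$.

Take a continuous field $\varphi_c$ supported in this neighborhood, with $\varphi_c(c)=\varepsilon_c$ and nowhere of the opposite sign. Put $\xi_c=\sum_{k\geq0}g_{k*}\varphi_c$. If $\varepsilon_c>0$, then
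\[
\iota_{-*}\xi_c=\xi_c,\qquad\xi_c-\iota_{+*}\xi_c=\varphi_c-\iota_{+*}\varphi_c\geq0 .
\]
The case $\varepsilon_c<0$ is symmetric. So $\xi_c$ satisfies \eqref{xiineq} with $\leq$.

Now shrink the supports, keeping the $\varphi_c$ bounded, and evaluate $\sum_c\xi_c$ at a corner $c'$. The tails of the series are uniformly small. Of the remaining terms only those with $g_k^c(c)=c'$ survive. By \eqref{conn} they are positive multiples of $\varepsilon_{c'}$, and one of them is $\varepsilon_{c'}$ itself. Hence $\xi=\xi_0+C\sum_c\xi_c$ has all the required properties when the supports are small and $C$ is large. $\square$

\subsection{Extension to the star}

\begin{Theorem}\label{dense}
Under (R1) and (R2), $\cO_+$ is open and dense in $]0,2\Omega[$.
\end{Theorem}

Proof. By Proposition \ref{attr} the hypotheses of Proposition \ref{field} hold for a dense set of $\omega$. We construct a multiplier from the field $\xi$.

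{\it Step 1.} Choose a continuous plane field $X$ along $\Gamma$ with $[X]=\xi$, tangent to $\partial D$ on the surface arcs, and with $X\Delta<0$ at all turning points. This is possible because $d_qI_+$ and $d_q\Delta$ are independent at turning points, and because at the corners $\xi$ points out of the surface arcs. Extend $X$ to $\overline D$, tangent to $\partial D$, and approximate it uniformly by a $C^2$ tangent field $X^0$. The inequalities \eqref{xiineq} for $[X^0]$ and $X^0\Delta<0$ persist.

At a turning point $e_\pm$ spans the kernel of $h$, and the other eigenvalue of $h$ is positive. So $\mathcal L_{X^0}h(e_\pm,e_\pm)$ has the sign of $X^0\det h=-a^2X^0\Delta$, which is positive.

At a $+$glancing point let $s$ be the oriented arc length. Write $e_+=k\partial_s$ at that point and $X^0=x^0(s)\partial_s$ on $\partial D$. The derivative $dI_+/ds$ is a positive multiple of $\bN\cdot e_+$, whose $s$-derivative is $\kappa/k$. Hence
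\[
e_+(X^0I_+)=k\,x^0\,d^2I_+/ds^2
\]
has the sign of $x^0$. This is positive by \eqref{xiineq}, since $\iota_{+*}=-1$ there. At a $-$glancing point $e_-(X^0I_-)$ likewise has the sign of $x^0$, which is negative. By \eqref{Lie}, $\mathcal L_{X^0}h(e_\pm,e_\pm)>0$ at the $\pm$glancing points.

{\it Step 2.} Put $A=e_+(X^0I_+)$. By \eqref{Lie} it is a $C^1$ function on $\Delta>0$. It is positive near the turning points and near the $+$glancing points. By \eqref{ends} and \eqref{xiineq}, $\int A\,dz>0$ on every $+$ray which is not a point.

Let $0\leq\zeta\leq1$ be a smooth function of $\Delta$ which is $0$ for $\Delta\leq\delta$ and $1$ for $\Delta\geq2\delta$. For small $\delta$ we still have $\int\zeta A\,dz>0$ on these rays. Indeed, since $e_+\Delta\neq0$ at turning points, a ray meets $\{\Delta\leq2\delta\}$ only in short end pieces. On these the continuous function $X^0I_+$ varies little. The rays concerned stay away from the glancing points, so their integrals $\int A\,dz$ have a positive lower bound.

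Thus on each ray $\hat A=\int\zeta A\,dz/\int\zeta\,dz$ is positive. Let $0\leq\zeta_1\leq1$ be a smooth function of $I_+$ which vanishes near the two extreme values and equals $1$ on every ray where $A$ is not everywhere positive. Integrating along the $+$ray through $q$, put
\[
g(q)=\zeta_1\int_{\rm lower\ end}^q\zeta\,(\hat A-A)\,dz,\qquad X^+=\frac{g}{e_-I_+}\,e_- .
\]
The function $g$ is $C^1$ and vanishes on $\Gamma$ and near the turning points. So $X^+$, extended by $0$, is a $C^1$ field which vanishes on $\partial D$. We have $X^+I_-=0$ and
\[
e_+\big((X^0+X^+)I_+\big)=(1-\zeta\zeta_1)A+\zeta\zeta_1\hat A>0 .
\]
Construct $X^-$ for the $-$rays in the same way. By \eqref{Lie}, $X^0+X^++X^-$ is a multiplier. $\square$

\bigskip
{\bf Historical Remarks}

\medskip
The focusing of internal waves onto attractors was described by Maas and Lam \cite{ML}. The mixed type equation for a rotating stratified fluid was studied by Friedlander and Siegmann \cite{FS}. Its attractors were computed by Dintrans, Rieutord and Valdettaro \cite{DRV} for a Boussinesq fluid in a container. Prat, Ligni\`eres and Ballot \cite{PLB} argued that attractors caused by rigid walls should not occur in stars. No wall is present here, but we do use that $N$ is bounded at the surface.

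The idea of passing from attractors through an escape function to a Mourre estimate is due to Colin de Verdi\`ere and Saint-Raymond \cite{CSR,CdV}, for operators of order $0$ on closed manifolds. Dyatlov, Wang and Zworski \cite{DWZ} treated plane tanks with constant coefficients, by means of a circle map made of two involutions, and Li \cite{Li} allowed corners. These works assume hyperbolicity of the ray dynamics. The case of central gravity, where the type changes, is proposed as an extension in \cite{CV}. Proposition \ref{attr} follows the classical argument for the devil's staircase \cite{KH}, which was applied to trapezoidal tanks in \cite{LBC}. Vector field multipliers for equations of mixed type go back to Friedrichs and Morawetz, see \cite{Mor}.

\section{The absolutely continuous spectrum}

We suppose $\Omega>0$, (R1), (R2) and (E$_m$), and work in $\fH_m$. First we recall what is needed from Mourre's theory \cite{Mou}.

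Let $\mathsf T_t=e^{it\mathsf A}$ be a unitary group. A bounded operator $\mathsf S$ is of class $C^2_u(\mathsf A)$ if $t\mapsto\mathsf T_{-t}\mathsf S\mathsf T_t$ is $C^2$ in norm. These operators form an algebra which is stable under inversion and holomorphic functional calculus. A self-adjoint operator $H$ is of this class if its resolvent is. It satisfies a Mourre estimate at $\omega$ if, for some $c>0$ and the spectral projection $E$ of some open interval around $\omega$,
\[
E\,i[H,\mathsf A]\,E\geq cE+\text{a compact operator}.
\]
For operators of class $C^2_u(\mathsf A)$ the following holds.

\medskip
{\bf (M1)} \cite[Theorem 7.2.9]{ABG}. Two operators whose resolvents differ by a compact operator satisfy a Mourre estimate at the same points.

{\bf (M2)} \cite[Chapter 7]{ABG}, \cite{Sah}. A Mourre estimate at $\omega$ implies that some neighborhood of $\omega$ contains no singular continuous spectrum and only finitely many eigenvalues, counted with multiplicity. Away from these eigenvalues, the spectral measure of any vector in $\mathsf D(\mathsf A)$ has a continuous density in that neighborhood.

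\subsection{The conjugate operator}

Fix $\omega\in\cO_+$ and a multiplier $X$. The defining inequality is convex and open in $C^1$, and it is void near the poles. So we may suppose that $X$ is symmetric under $x\mapsto-x$, zero near the poles, of class $C^2$, and smooth near the axis. (Near $\partial D$ one mollifies in co-ordinates which flatten this $C^3$ curve.) By rotation $X$ becomes a $C^2$ field on $\overline\fD$, tangent to $\partial\fD$ and without azimuthal component. Let $\psi_t$ be its flow, and $\varphi_t=\psi_{-t}$.

Let $\mathsf T_t=e^{it\mathsf A}$ act on each Cartesian component $g$ of $U$, with its weight $\varrho=\rho$ or $\rho_1$, by
\[
g\mapsto\Big(\frac{\varrho\circ\varphi_t}{\varrho}\det D\varphi_t\Big)^{1/2}g\circ\varphi_t .
\]
We also use the non-unitary maps
\[
\mathsf W_tU=\Big(w^{-1}(\det D\varphi_t)(D\varphi_t)^{-1}(w\bv)\circ\varphi_t,\ \ b\circ\varphi_t,\ \ \Pi\circ\varphi_t\Big).
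\]
Both preserve $\fH_m$. Under $\mathsf W_t$ the divergence $\dv(w\bv)$ becomes $(\det D\varphi_t)\dv(w\bv)\circ\varphi_t$. Therefore $\mathsf W_t$ preserves $\mathsf D(Z_0)$, and a change of variables gives
\begin{equation}\label{inv}
\mathsf W_t^*Z_a\mathsf W_t=Z_a .
\end{equation}
Both $\mathsf C_t=\mathsf T_{-t}\mathsf W_t$ and $\mathsf M_t(\lambda)=\mathsf W_t^*(Z_b-\lambda)\mathsf W_t$ are multiplications by matrices. A dot will denote $d/dt$ at $t=0$.

\begin{Lemma}\label{reg}
$Z_0$, $Q$ and $H$ are of class $C^2_u(\mathsf A)$. For $U\in\mathsf D(Z_0)$,
\begin{equation}\label{comm}
(i[Z_0,\mathsf A]U|U)=(\dot{\mathsf M}(\omega)U|U)-2\operatorname{Re}\big((Z_0-\omega)U\,|\,\dot{\mathsf C}U\big).
\end{equation}
\end{Lemma}

Proof. The function $Xu$ is $C^2$ and vanishes on $\partial\fD$, so $Xu/u\in C^1(\overline\fD)$. Let $\varrho$ be a power of $u$ times a smooth positive function of $u$, as all our weights are. Then $X\log\varrho\in C^1(\overline\fD)$, and
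\[
\frac{\varrho\circ\psi_t}{\varrho}=\exp\int_0^t(X\log\varrho)\circ\psi_s\,ds
\]
is $C^2$ in $t$ with values in $C(\overline\fD)$. The same is true of $D\psi_t$ and $\bN\circ\psi_t$, hence of $\mathsf C_t$ and $\mathsf M_t$. By \eqref{inv},
\[
\mathsf T_{-t}(Z_0-i)^{-1}\mathsf T_t=\mathsf C_t(Z_a+\mathsf M_t(i))^{-1}\mathsf C_t^* .
\]
This is $C^2$ in norm. Differentiating at $t=0$ and using $\dot{\mathsf M}(\lambda)=\dot{\mathsf M}(0)-\lambda(\dot{\mathsf C}+\dot{\mathsf C}^*)$, we get \eqref{comm}.

Next, $\mathsf T_{-t}K_C\mathsf T_t=J_t^*\cK_tJ_t$, where $J_t:\fH\to L^2(\fD)$ is a multiplication operator, $C^2$ in norm. The kernel of $\cK_t$ is the kernel defining $K_C$, evaluated at $(\psi_t\bx,\psi_t\by)$. Now $|\psi_t\bx-\psi_t\by|\asymp|\bx-\by|$, and the first two $t$-derivatives of $\psi_t\bx-\psi_t\by$ are $O(|\bx-\by|)$. So the kernel and its first two $t$-derivatives are $O(|\bx-\by|^{-1})$. By dominated convergence $\cK_t$ is $C^2$ in the Hilbert-Schmidt norm. Thus $K_C$ is of class $C^2_u(\mathsf A)$. By \eqref{H} and \eqref{res}, so are $Q$ and $H$. $\square$

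\subsection{The Mourre estimate}

\begin{Proposition}\label{mourre}
$H$ satisfies a Mourre estimate at $\omega$.
\end{Proposition}

Proof. By (M1) it suffices to treat $Z_0$. If the estimate fails, there is an orthonormal sequence $U_n$ with $(Z_0-\omega)U_n\to0$ along which the commutator form has upper limit $\leq0$. By \eqref{comm},
\begin{equation}\label{contra}
\limsup(\dot{\mathsf M}(\omega)U_n|U_n)\leq0 .
\end{equation}
We refute this by compensated compactness \cite{Tar}. The sequence $\Pi_n$ is bounded in $\mathfrak W$, so $\Pi_n\to0$ in $L^2(\rho_1)$ by \eqref{cpt}.

{\it Step 1. The form of $Z_b-\omega$.} Write $V=(\bv,b)\in\mathbb C^4$, and let $\fB_{\bx}(V)$ be the Hermitian form of the matrix $Z_b-\omega$ at $\bx$. Put
\[
r_1=v_\phi+2i\Omega v_\varpi/\omega,\qquad r_2=b+i\bN\cdot\bv/\omega,\qquad v'=(v_\varpi,v_z).
\]
Completing squares, we find off the axis
\begin{equation}\label{Boff}
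\fB=\omega^{-1}h(v',\bar v')-\omega|r_1|^2-\omega|r_2|^2 .
\end{equation}
Let $v_\pm$ be the components of $\bv$ along the unit eigenvectors of $-i\be_3\times$ with eigenvalues $\pm1$. On the axis $h=\operatorname{diag}(a^2,N^2-\omega^2)$, and
\begin{equation}\label{Bon}
\fB=(2\Omega-\omega)|v_+|^2-(2\Omega+\omega)|v_-|^2+\omega^{-1}(N^2-\omega^2)|v_z|^2-\omega|r_2|^2 .
\end{equation}

{\it Step 2. The limit measure.} Along a subsequence the matrix valued measures $\rho V_n\otimes\bar V_n\,d\bx$ converge weakly on the compact set $\overline\fD$. So there are a probability measure $\mu$ on $\overline\fD$ and positive linear functionals $\langle\cdot\rangle_{\bx}$ on Hermitian forms, with $\langle|V|^2\rangle_{\bx}=1$, such that
\[
\int\rho\,\mathfrak F_{\bx}(V_n)\,d\bx\to\int\langle\mathfrak F_{\bx}\rangle_{\bx}\,d\mu
\]
for every continuous field of forms $\mathfrak F$. We claim that, $\mu$-almost everywhere,

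\smallskip
(i) $\langle|r_2|^2\rangle=0$, and off the axis also $\langle|r_1|^2\rangle=0$;

(ii) $\langle\fB\rangle=0$;

(iii) on the axis, $(2\Omega-\omega)^2\langle|v_+|^2\rangle=(2\Omega+\omega)^2\langle|v_-|^2\rangle$.
\smallskip

The $b$-component of $(Z_0-\omega)U$ is $-\omega r_2$, and the azimuthal one is $-\omega r_1+m\theta\Pi/\varpi$. This gives (i).

For $\zeta\in C^1(\overline\fD)$, pair $(Z_0-\omega)U_n$ with $(\zeta V_n,0)$. The pressure term is a multiple of $\int\Pi_n\dv(\zeta w\bar{\bv}_n)$. It tends to $0$, because the divergence is bounded in $L^2(1/\rho_1)$. This gives (ii).

For (iii) take $\bm Y=\zeta\rho\theta^2\nabla u$. To cover the center, take also $\bm Y=\zeta\rho\theta^2\be_3$ with $\zeta\in C^1_0(\fD)$. In both cases $|\operatorname{curl}\bm Y|\leq C\rho$. Hence, by the density of $C_0^\infty$ in $\mathfrak W$,
\[
\int\bm Y\cdot(\nabla\Pi_n\times\nabla\bar\Pi_n)=\int\Pi_n\nabla\bar\Pi_n\cdot\operatorname{curl}\bm Y\to0 .
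\]
Up to $o(1)$ in $L^2(\rho)$, the vector $i\theta\nabla\Pi_n$ is the velocity component of $(Z_b-\omega)U_n$. On the axis $\bm Y$ is vertical, and $\be_3\cdot(\by\times\bar{\by})$ is a constant multiple of $|y_+|^2-|y_-|^2$. This gives (iii), the poles included.

{\it Step 3. Positivity.} We define a real symmetric $2\times2$ matrix $\mathsf q$. Off the axis it is $\langle\operatorname{Re}v'\otimes\bar v'\rangle$. On the axis it is $\operatorname{diag}(2\omega^2s/a^4,\langle|v_z|^2\rangle)$, where $s$ is the common value in (iii). Note that there
\[
(2\Omega-\omega)\langle|v_+|^2\rangle-(2\Omega+\omega)\langle|v_-|^2\rangle=2\omega s/a^2 .
\]
In both cases $\mathsf q\geq0$, and $\mathsf q\neq0$ by (i) and $\langle|V|^2\rangle=1$. By \eqref{Boff}, \eqref{Bon}, (i) and (ii) we have $\operatorname{tr}(h\mathsf q)=0$. The traceless matrix $\mathsf q^{1/2}h\mathsf q^{1/2}$ has an orthonormal basis of null vectors. So $\mathsf q$ is a sum of two matrices $e\otimes e$ with $h(e,e)=0$. Since $X$ is a multiplier,
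\begin{equation}\label{pos}
\operatorname{tr}\big((\mathcal L_Xh)\mathsf q\big)>0\qquad\mu\text{-almost everywhere}.
\end{equation}

A change of variables writes the part of $(\mathsf M_t(\omega)U|U)$ which does not contain $\Pi$ as
\[
\int\rho\,j_t\,\fB_{\psi_t(\bx)}(c_tD\psi_t\,\bv,\ b)\,d\bx .
\]
Here $j_t,c_t$ are scalar functions with $j_0=c_0=1$, and they are $C^2$ in $t$ with values in $C(\overline\fD)$. The flow preserves the meridian planes and the azimuthal direction. On the axis $D\psi_t$ is diagonal with equal horizontal entries. So \eqref{Boff}, \eqref{Bon} and (i) give
\[
\big\langle\fB_{\psi_t(\bx)}(c_tD\psi_t\bv,b)\big\rangle_{\bx}=\omega^{-1}c_t^2\operatorname{tr}\big((\psi_t^*h)\mathsf q\big)+O(t^2).
\]
When we differentiate at $t=0$, the derivatives of $j_t$ and $c_t$ multiply $\operatorname{tr}(h\mathsf q)=0$. Therefore
\[
\lim(\dot{\mathsf M}(\omega)U_n|U_n)=\omega^{-1}\int\operatorname{tr}\big((\mathcal L_Xh)\mathsf q\big)d\mu .
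\]
By \eqref{pos} this contradicts \eqref{contra}. $\square$

\subsection{Incompleteness of the normal modes}

\begin{Lemma}\label{ess}
The essential spectrum of $Z_m$ contains $[-2\Omega,2\Omega]$.
\end{Lemma}

Proof. It suffices to treat $Z_0$ on $\fH_m$. Complex conjugation exchanges $(m,\omega)$ and $(-m,-\omega)$, so let $0<\omega<2\Omega$. On the equatorial plane $\Delta>0$. Near an interior point of it, off the axis, take a smooth first integral $I$ of $e_+$ with $\nabla I\neq0$, and a cut-off function $\zeta(\varpi,z)\not\equiv0$. Let $U_n$ be $e^{inI+im\phi}$ times
\[
v'=\zeta e_++\frac{\zeta_1}n\nabla I,\quad v_\phi=-\frac{2i\Omega}{\omega}\zeta p_+,\quad b=-\frac i\omega\zeta\,\bN\cdot e_+,\quad\Pi=\frac{\zeta_2}n .
\]
Since $e_+I=0$, we can choose $\zeta_1$ so that $\dv(w\bv_n)=O(1/n)$. The meridional component of $(Z_0-\omega)U_n$ has amplitude $\omega^{-1}\zeta he_++\theta\zeta_2\nabla I+O(1/n)$. As $he_+$ is orthogonal to $e_+$, it is parallel to $\nabla I$, and a choice of $\zeta_2$ cancels the main term. The other components are $O(1/n)$. Since $U_n\rightharpoonup0$ and $\|U_n\|\not\to0$, Weyl's criterion applies. $\square$

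\medskip
We put $\cO=\cO_+\cup(-\cO_+)$. This set does not depend on $m$.

\begin{Theorem}\label{main}
Consider an admissible equilibrium with $\Omega>0$ which satisfies (R1) and (R2). Then $\cO$ is open and dense in $[-2\Omega,2\Omega]$, and for every $m$ satisfying (E$_m$) the following holds.

1) The absolutely continuous spectrum of $Z_m$ contains $[-2\Omega,2\Omega]$. In particular the closed span of the eigenfunctions has infinite codimension in $\fH_m^0$.

2) In $\cO$ there is no singular continuous spectrum. The eigenvalues in $\cO$ have finite multiplicity and lie in a set $\mathcal P_m$ which has no accumulation point in $\cO$.

3) If $U(0)$ lies in the absolutely continuous subspace, then $\mathcal E(U(t))$ is constant, while, as $t\to\pm\infty$,
\[
U(t)\rightharpoonup0,\qquad\int_\fD\frac{|\delta P|^2}{\gamma P}d\bx\to0,\qquad\sup_{\mathbb R^3}|\delta\Phi|\to0 .
\]

4) Let $U_1\in\fH_m^0\cap C^1(\overline\fD)$, and let $U$ solve $\partial_tU+iZU=e^{-i\omega t}U_1$, $U(0)=0$. Then $\lim_{t\to\infty}\mathcal E(U(t))/t$ exists and is a continuous function of $\omega\in\cO\setminus\mathcal P_m$. For $\omega$ in an open dense subset of $[-2\Omega,2\Omega]$, it is positive for some $U_1$.
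\end{Theorem}

Proof. The density of $\cO$ is Theorem \ref{dense}. Let $\mathcal P_m$ be the set of eigenvalues of $H$ in $\cO$. Lemma \ref{reg}, Proposition \ref{mourre} and (M2) give 2) for $H$ on $\cO_+$, and complex conjugation gives it on $-\cO_+$. It then holds for $Z_m$, which is unitarily equivalent to a part of $H$.

By Lemma \ref{ess} the open set $\cO\setminus\mathcal P_m$ lies in the spectrum of $Z_m$, and by 2) it carries no singular spectrum. So it lies in the absolutely continuous spectrum. Its closure is $[-2\Omega,2\Omega]$, which proves 1).

In 3) the weak convergence is the Riemann-Lebesgue lemma. The map $U\mapsto\delta\Phi$ is compact from $\fH$ to $L^\infty(\mathbb R^3)$. If $U(0)\in\mathsf D(Z_m)$, then $\Pi(t)$ is bounded in $\mathfrak W$ and tends to $0$ in $L^2(\rho_1)$ by \eqref{cpt}. General data follow by density.

In 4), $U_1\in\mathsf D(\mathsf A)$, and hence $QU_1\in\mathsf D(\mathsf A)$ by Lemma \ref{reg}. By (M2) the spectral measure $\mu_1$ of $U_1$ has a continuous density $\mu_1'$ on $\cO\setminus\mathcal P_m$. So
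\[
\frac{\mathcal E(U(t))}t=\int\frac{4\sin^2(t(\lambda-\omega)/2)}{t(\lambda-\omega)^2}d\mu_1(\lambda)\to2\pi\mu_1'(\omega).
\]
The admitted $U_1$ are dense in $\fH_m^0$. By 1) their densities cannot all vanish on a subinterval of $\cO\setminus\mathcal P_m$. $\square$

\medskip
Theorems \ref{exist}, \ref{sa}, \ref{main} and Proposition \ref{rest} together give the result announced in Section 1.

\begin{Theorem}\label{slow}
Let $u_0$ be any spherical admissible equilibrium, and let $u_\Omega$ be the rotating stars of Theorem \ref{exist}. There is $\Omega_0>0$ such that, for all $m\neq0$ and $0\leq\Omega<\Omega_0$, the operator $Z_m$ is self-adjoint, and its eigenfunctions are complete if and only if $\Omega=0$. For $0<\Omega<\Omega_0$ all conclusions of Theorem \ref{main} hold.
\end{Theorem}

\begin{Remark}
The continuous spectrum belongs to the displacement equation \eqref{xi} as well. If the spectral support of a solution $U(t)$ avoids $0$, then $U(t)$ arises from a solution $\bxi$ of \eqref{xi}, namely the velocity component of $iZ_m^{-1}U(t)$.
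\end{Remark}

\begin{Remark}
We do not exclude eigenvalues embedded in $[-2\Omega,2\Omega]$, nor singular continuous spectrum in the nowhere dense complement of $\cO$. Frequencies $|\omega|>2\Omega$, stars with convective zones, and models with $N$ unbounded at the surface are not treated here.
\end{Remark}

\end{document}
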